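\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Hm}{{\mathcal H}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\setlength\parskip{4pt}
\title[Regularity of stable codimension 1 varifolds]{A short proof of the regularity theorem for stable codimension 1 integral varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Wickramasekera's theorem that a stable codimension 1 integral varifold without classical singularities is smoothly embedded outside a set of codimension 7, and that such varifolds form a compact class under mass bounds. The proof applies in every dimension, in every smooth Riemannian manifold, and for every H\"older exponent $\alpha\in(0,1)$ in the definition of a classical singularity. Like the original proof, it starts from the Schoen--Simon theorem. In place of the distance to a union of half-hyperplanes, it uses as excess the density drop together with the tilt along an axis. This removes the Lipschitz approximation, the graphical decomposition at all scales near the axis, and the inductions on the number of half-hyperplanes.
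\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a stationary integral $n$-varifold in an $(n+1)$-dimensional Riemannian manifold whose regular part is stable. This paper is concerned with the following question:

\emph{With no assumption on its size, why must the singular set be small once there is no point at which three or more sheets meet along a common edge?}

That it must be small is a theorem of N.~Wickramasekera \cite{W}. Call a singular point \emph{$\alpha$-classical} if, in some ball about it, the support is a finite union of embedded $C^{1,\alpha}$ hypersurfaces-with-boundary which have a common $C^{1,\alpha}$ boundary through the point and are otherwise disjoint. The \emph{$\alpha$-Structural Hypothesis} of \cite{W} is that there are no such points.

\noindent{\sc Regularity and Compactness Theorem} (\cite{W}). \emph{Let a stable integral $n$-varifold on a smooth $(n+1)$-dimensional Riemannian manifold satisfy the $\alpha$-Structural Hypothesis. Then its singular set is empty for $n\le6$, is discrete for $n=7$, and has Hausdorff dimension at most $n-7$ for $n\ge8$. The class of these varifolds is compact under mass bounds.}

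In \cite{W} this is proved for $\alpha\in(0,1)$ in Euclidean space and for $\alpha\in(0,1/2)$ in a manifold. We prove it for $\alpha\in(0,1)$ in both settings at once (Theorem~\ref{main}).

R.~Schoen and L.~Simon \cite{SS} had reached the same conclusions assuming that the singular set is $\Hm^{n-2}$-null. Their theorem is the only way in which stability enters our argument. It now has a short proof, due to C.~Bellettini \cite{B}, whose method has been developed further by G.~Wang and X.~Zhang \cite{WZ}. That method needs a size assumption in order to integrate across the singular set; see the discussion in \cite{MX}. The passage from the size assumption to the structural one is the subject of the 165 pages of \cite{W}. The later treatments known to us, such as \cite{MW} and \cite{MX}, extend the scheme of \cite{W} to wider classes. We use no result from any of these papers other than \cite{SS}.

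\noindent{\bf Outline of the method:} We induct on a half-integer $\theta$, so that the Schoen--Simon theorem applies away from the set $T$ of points of density at least $\theta$. Let $F(Z,s)$ be a smoothed density ratio at centre $Z$ and radius $s$, minus $\theta$. Three observations shorten the proof.

First, differentiating $F$ with respect to its centre gives a Harnack inequality on $T$ (Lemma~\ref{harnack}). The value of $F$ at one point of $T$ controls its value at all nearby points of $T$, and also their positions. This holds whatever the shape of the varifold, so no smallness hypothesis has to be carried from one centre to another.

Second, $F$ can be bounded above using graphical information in a single region of fixed size (Section~\ref{upper}). Nothing needs to be known about the varifold near $T$.

Third, we define the fine excess to be $F$ plus the tilt along an $(n-1)$-dimensional axis. No cone appears in this definition. In the blow-up each sheet is compared with its own half-hyperplane, and it does not matter how these cluster. One decay lemma (Lemma~\ref{decay}) then covers unions of half-hyperplanes with any multiplicities and any opening angle, including those which collapse to a hyperplane.

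The decay lemma produces a classical singularity whenever the fine excess is much smaller than the excess relative to hyperplanes (Section~\ref{MD}). A touching-ball argument then shows that the sheets of a blow-up over a hyperplane coincide (Section~\ref{coarse}), and a second one shows that points with a planar tangent cone are regular (Section~\ref{sheeting}).

\noindent{\bf Sources of the ideas:} The overall strategy is Wickramasekera's. From \cite{W} we take the induction on density, the use of \cite{SS} away from $T$, the distinction between coarse and fine excess, the non-concentration of tilt, the exclusion of piecewise linear blow-ups by a horizontal variation and by fine decay, and the use of the boundary point lemma. The variation normal to the axis, the role of the absence of gaps in $T$, and the reflection argument go back to Simon \cite{S2}. Lemmas~\ref{harnack} and~\ref{bookmass} replace his $L^2$-estimates and their higher multiplicity versions in \cite{W} and \cite{DMS}. Obtaining homogeneity of blow-ups from the monotonicity formula is due to Hardt and Simon \cite{HS}. Control of the tilt along a spine by density drops appears in \cite{S3} and \cite{NV}, and differentiation with respect to the centre is used for the frequency function in \cite{DMSV}. Y.~Bi \cite{Bi} has recently used the density deficit, in an estimate uniform in the angle between two planes, for minimal surfaces of density two at infinity.

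\section{Notation}

We take $n\ge2$; for $n=1$ see Section~\ref{end}. The open ball with centre $X$ and radius $s$ is $B_s(X)$, and $B_s=B_s(0)\subset\R^{n+1}$.

For an integral $n$-varifold $V$, $\|V\|$ is the weight, $\spt V$ is the support of $\|V\|$, and $\Theta(X)$ is the density. The set $\reg V$ consists of the points near which $\spt V$ is a smooth embedded hypersurface, and $\sing V=\spt V\setminus\reg V$. The multiplicity 1 varifold of a hypersurface $M$ is $|M|$.

In $\R^{n+1}$, $\nu$ is a unit normal to the approximate tangent plane of $V$; its sign will not matter. The tangential gradient and divergence are $\nabla$ and $\dv_V$. Integrals over open subsets of $\R^{n+1}$ are taken with respect to $\|V\|$. Given a unit vector $\xi$ we write $h(X)=\xi\cdot X$. Then $|\nabla h|^2=1-(\nu\cdot\xi)^2$, so for a suitable sign of $\nu$,
\begin{equation}\label{tilt}
|\nu-\xi|\le\sqrt2\,|\nabla h|.
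\end{equation}

An \emph{axis} is an $(n-1)$-dimensional subspace $L$. Given $L$, we write $X=x+y$ with $x\in L^\perp$ and $y\in L$, and $\nu_L$ is the projection of $\nu$ to $L$. A \emph{book} is a stationary finite sum of half-hyperplanes bounded by one axis. A book which is not a multiple of a hyperplane is a \emph{classical cone}; it has at least three distinct half-hyperplanes.

Let $\phi(X)=c_n\exp(-1/(1-|X|^2))$ in $B_1$ and $\phi=0$ elsewhere, with $c_n$ chosen so that $\phi$ has integral 1 over a hyperplane through $0$. Define $\psi$ by $D\phi=-\psi X$. Both functions are smooth, and positive in $B_1$. Put $\phi_{Z,s}(X)=\phi((X-Z)/s)$, define $\psi_{Z,s}$ likewise, and set
\[
\Theta(Z,s)=s^{-n}\int\phi_{Z,s},\qquad H_\xi(Z,s)=s^{-n-2}\int\phi_{Z,s}\,(h-h(Z))^2 .
\]
Thus $\Theta(Z,s)$ is a weighted mean of the usual mass ratios at radii less than $s$.

\section{Statement of the main theorem}\label{statement}

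Let $N$ be a smooth $(n+1)$-dimensional Riemannian manifold and let $\alpha\in(0,1)$. Let $\mathcal S_\alpha$ be the class of integral $n$-varifolds $W$ on $N$ with the following properties.
\begin{itemize}
\item[($\mathcal S1$)] $W$ is stationary.
\item[($\mathcal S2$)] $W$ is stable: the second variation of area is non-negative for every normal variation compactly supported in a two-sided open subset of $\reg W$.
\item[($\mathcal S3$)] $W$ has no $\alpha$-classical singularity.
\end{itemize}
Call a set \emph{small} if it is empty when $n\le6$, discrete when $n=7$, and of Hausdorff dimension at most $n-7$ when $n\ge8$.

\begin{theorem}[{\sc Regularity and Compactness Theorem}]\label{main}
{\rm(a)} If $W\in\mathcal S_\alpha$, then $\sing W$ is small.

{\rm(b)} A sequence in $\mathcal S_\alpha$ with locally uniformly bounded mass has a subsequence converging as varifolds to some $W\in\mathcal S_\alpha$. The convergence is locally smooth, with multiplicity, in $N\setminus\sing W$.
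\end{theorem}

We use the Schoen--Simon theory in the following form.

\begin{theorem}[\cite{SS}, Theorems 1--3]\label{SS}
Let $g_k$ be Riemannian metrics converging smoothly to a metric on an open subset of $\R^{n+1}$. Let $V_k$ be integral $n$-varifolds, stationary and stable for $g_k$, with $\Hm^{n-2}(\sing V_k)=0$ and $V_k\to V$. Then $\sing V$ is small. Near a point of $\reg V$ of density $q$, and for large $k$, $V_k$ is a sum of $q$ ordered smooth graphs over $\reg V$. Any two of them are disjoint or equal, and they converge smoothly to $\reg V$.
\end{theorem}

\noindent{\bf Remarks:} {\bf(1)} The results of \cite{SS} concern orientable hypersurfaces of multiplicity 1, and one applies them locally to $\reg V_k$. Since $\Hm^{n-1}(\sing V_k)=0$, a cut-off argument shows that $|\reg V_k|$ is stationary. For the same reason the complement of $\sing V_k$ in a ball is simply connected, so $\reg V_k$ is orientable there. The multiplicity of $V_k$ is constant on each graph by the constancy theorem. Discreteness for $n=7$ is the usual consequence of the other assertions: at an accumulation point of $\sing V$, some tangent cone would have a singular ray.

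{\bf(2)} In the Euclidean setting, the stability hypothesis of \cite{W} implies ($\mathcal S2$); apply it in the complement of the singular set. In a manifold, \cite{W} expresses stability through the inequality (1.17) of \cite{SS}. That inequality is the form of stability from which Theorem~\ref{SS} is proved, so our argument applies unchanged with that definition.

Besides the monotonicity formula, the constancy theorem, Allard's integral compactness theorem (see \cite{AW}, \cite{S1}) and linear elliptic theory, we use three classical facts about stationary integral varifolds.
\begin{itemize}
\item[(A)] If a tangent cone at $Z$ is a hyperplane of multiplicity $q$, and $\Theta\ge q$ on the support near $Z$, then $Z$ is regular (\cite{AW}, Section 8, applied after dividing the multiplicity by $q$).
\item[(B)] The points at which no tangent cone is translation invariant along an $(n-2)$-dimensional subspace form a set of dimension at most $n-3$, which is empty if $n=2$ (\cite{A}, 2.26 and 2.28).
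\item[(C)] A stationary integral 1-varifold is a locally finite network of geodesic arcs \cite{AA}.
\end{itemize}

\section{Rescalings and the induction hypothesis}

Fix $W\in\mathcal S_\alpha$ and $\theta\in\{1,\frac32,2,\dots\}$, and let $T$ be the closed set $\{\Theta\ge\theta\}$. Until Section~\ref{end} we assume:

\noindent{\sc Induction Hypothesis $(H_\theta)$:} \quad $\Hm^{n-2}(\sing W\setminus T)=0$.

For $Z\in N$ and small $r>0$, the \emph{rescaling} $V=W_{Z,r}$ is the image of $W$ under $r^{-1}\exp_Z^{-1}$, where $T_ZN$ is identified with $\R^{n+1}$ by any linear isometry. We regard $V$ as a Euclidean integral varifold with the same multiplicity as $W$, and we again write $T$ for the image of $T$. We put
\[
\kappa=r^2,\qquad V^s=W_{Z,sr},\qquad F(\cdot\,,s)=\Theta(\cdot\,,s)-\theta .
\]
The centres of our rescalings always stay in a compact set. Positive constants $C,c$ may depend on this set and on $N,W,\theta,\alpha$. In a sequence of rescalings we often omit the index $k$, and we pass to subsequences without relabelling.

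The metric for which $V$ is stationary differs from the Euclidean one by $O(\kappa)$ in $C^l(B_{1000})$ for every $l$. Hence
\begin{equation}\label{fv}
\Big|\int\dv_VY\Big|\le C\kappa\int(|Y|+|DY|)\qquad\text{for }Y\in C^1_c(B_{500};\R^{n+1}).
\end{equation}
Geodesic and Euclidean distances agree up to a factor $1+O(\kappa)$. So the monotonicity formula in $N$ gives, for $Z\in B_{100}$ and $0<s'\le s\le200$,
\begin{equation}\label{mono}
F(Z,s')\le F(Z,s)+C\kappa,\qquad\text{and}\qquad F(Z,s)\ge-C\kappa\ \text{ if }Z\in T.
\end{equation}
It also gives $cs^n\le\|V\|(B_s(Z))\le Cs^n$ if $Z\in\spt V$.

A sequence of rescalings with $\kappa\to0$ subconverges to a stationary integral varifold in $\R^{n+1}$. The supports converge locally in Hausdorff distance, and limits of points of $T$ have density at least $\theta$. By $(H_\theta)$, \emph{Theorem~\ref{SS} applies to the sequence in every open set which misses $T$ for all large $k$}.

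To \emph{recentre} $V$ at $Z\in B_{100}$ is to pass to the rescaling with the same $r$ centred at the corresponding point of $N$. The change of coordinates may be taken to be $X\mapsto X-Z$, up to an error $O(\kappa)$ in $C^2$.

Finally, for a rescaling $V$ we define the \emph{density drop} $f$, the \emph{coarse excess} $E$ and the \emph{fine excess} $Q$ by
\[
f=|F(0,100)|,\qquad E^2=\min_{|\xi|=1}H_\xi(0,1),\qquad Q^2=f+\min_{L}\int_{B_{100}}|\nu_L|^2 .
\]

\section{Estimates at points of high density}

\begin{lemma}
Let $Z\in B_{100}$ and $0<s\le100$. Write $R=\nu\cdot(X-Z)$ and $\tilde h=h-h(Z)$. Then, for every vector $e$,
\begin{align}
s\,\partial_s\Theta(Z,s)&=s^{-n-2}\int\psi_{Z,s}R^2+O(\kappa),\label{ds}\\
s\,e\cdot D_Z\Theta(Z,s)&=s^{-n-1}\int\psi_{Z,s}R\,(\nu\cdot e)+O(\kappa|e|),\label{dZ}\\
s\,\partial_sH_\xi(Z,s)&=s^{-n-4}\int\psi_{Z,s}\tilde h^2R^2-2s^{-n-2}\int\phi_{Z,s}\tilde h\,(\nu\cdot\xi)R+O(\kappa),\label{dH}\\
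\int_{B_s(Z)}|\nabla h|^2&\le Cs^{-2}\int_{B_{4s/3}(Z)}\tilde h^2+C\kappa s^n.\label{cacc}
\end{align}
\end{lemma}

\begin{proof}
Translate and dilate so that $Z=0$ and $s=1$; this preserves \eqref{fv}. The left sides of \eqref{ds}--\eqref{dH} are then the integrals of $\psi|X|^2-n\phi$, of $\psi X\cdot e$ and of $(\psi|X|^2-(n+2)\phi)h^2$. Add to these, respectively,
\begin{gather*}
\dv_V(\phi X)=n\phi-\psi|X|^2+\psi R^2,\qquad \dv_V(\phi e)=-\psi X\cdot e+\psi R\,(\nu\cdot e),\\
\dv_V(\phi h^2X)=h^2\dv_V(\phi X)+2\phi h^2-2\phi h\,(\nu\cdot\xi)R,
\end{gather*}
and use \eqref{fv}. For \eqref{cacc}, take $Y=\chi^2h\,\xi$ with $\chi$ a cut-off function.
\end{proof}

Integrating \eqref{ds} over $[s,2s]$ gives, for $s\le50$,
\begin{equation}\label{drop}
s^{-n-2}\int_{B_s(Z)}(\nu\cdot(X-Z))^2\le C\big(F(Z,2s)-F(Z,s)+C\kappa\big).
\end{equation}

The next lemma is the Harnack inequality mentioned in the introduction.

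\begin{lemma}\label{harnack}
Suppose that $0\in T$ and $f+\kappa\le\delta^2$. Then for $Z\in T\cap B_{10}$ and $0<s\le20$, and also for $Z=0$ and $0<s\le50$,
\[
|F(Z,2s)|+s^{-n-2}\int_{B_s(Z)}(\nu\cdot(X-Z))^2+\int_{B_{20}}(\nu\cdot Z)^2\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
For $Z=0$ this follows from \eqref{mono} and \eqref{drop}. For general $Z$, put $\psi_t=\psi_{tZ,40}$, $I=\int_0^1\psi_t\,dt$ and $J=\int_0^1t\,\psi_t\,dt$. Integrating \eqref{dZ} along the segment from $0$ to $Z$ gives
\[
F(Z,40)-F(0,40)=40^{-n-2}\int\Big(I\,(\nu\cdot X)(\nu\cdot Z)-J\,(\nu\cdot Z)^2\Big)+O(\kappa).
\]
The functions $I,J$ vanish outside $B_{50}$, and $J\ge c$ on $B_{20}$. Moreover
\[
I^2=2\int_0^1\psi_t\int_0^t\psi_{t'}\,dt'\,dt\le CJ .
\]
So the integrand is at most $C(\nu\cdot X)^2-\frac12J(\nu\cdot Z)^2$, and
\[
F(Z,40)+c\int_{B_{20}}(\nu\cdot Z)^2\le F(0,40)+C\int_{B_{50}}(\nu\cdot X)^2+C\kappa\le C\delta^2 .
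\]
Since $Z\in T$, the lemma follows from \eqref{mono} and \eqref{drop}.
\end{proof}

\begin{lemma}\label{height}
Suppose that $0\in T$ and $f+\kappa\le\delta^2$.

{\rm(a)} For $Z,s$ as in Lemma~\ref{harnack}, $0<s'\le s$ and every unit vector $\xi$,
\[
\big|H_\xi(Z,s)^{1/2}-H_\xi(Z,s')^{1/2}\big|\le C\delta\,\big(1+\log(s/s')\big).
\]

{\rm(b)} If also $H_\xi(0,1)\le\delta^2$, then $\int_{B_{30}}(h^2+|\nabla h|^2)\le C\delta^2$. Moreover, for $Z\in T\cap B_{10}$ and $0<s\le10$,
\[
|h(Z)|\le C\delta,\qquad\int_{B_s(Z)}\Big(s^{-2}(h-h(Z))^2+|\nabla h|^2\Big)\le C\delta^2s^{n-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{dH} and Lemma~\ref{harnack}, $|s\partial_sH_\xi|\le C\delta^2+C\delta H_\xi^{1/2}$. Thus $|s\partial_s(H_\xi+\delta^2)^{1/2}|\le C\delta$, which gives (a).

In (b), part (a) gives $H_\xi(0,50)\le C\delta^2$, and the first claim follows from \eqref{cacc}. By \eqref{tilt}, $|h(Z)|\le|\nu\cdot Z|+C|\nabla h|$ almost everywhere. Squaring and integrating over $B_{20}$ gives $|h(Z)|\le C\delta$. Hence $H_\xi(Z,20)\le C\delta^2$, and (a) gives $H_\xi(Z,2s)\le C\delta^2s^{-1/2}$. Apply \eqref{cacc} once more.
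\end{proof}

\section{Upper bounds for the density drop}\label{upper}

Each of the next two lemmas uses the first variation to move the weight $\phi$ into a region where the sheets can be counted.

\begin{lemma}\label{bookmass}
Let $L$ be an axis and $0<s\le1$. Suppose that for $s\le t\le2s$ and $y\in L\cap B_s$, the circle $\{x+y:|x|=t\}$ meets $V$ in $2\theta$ points counted with multiplicity. Then
\[
F(0,s)+cs^{-n}\int_{B_{s/2}}|\nu_L|^2\le Cs^{-n-2}\int_{B_{3s}}\Big((\nu\cdot x)^2+|x|^2|\nu_L|^2\Big)+C\kappa .
\]
\end{lemma}

\begin{proof}
We may take $s=1$. Write $t=|x|$ and regard $\phi$ as a function of $(t,y)$. Let $\eta(t)$ be smooth and non-increasing, equal to 1 for $t\le1$ and to 0 for $t\ge2$. Put
\[
\chi=\eta(t)\int_0^1\phi(\sigma t,y)\,d\sigma,\qquad\Phi(y)=\int_0^\infty\phi(t,y)\,dt .
\]
Then $\partial_t(t\chi)=\phi+\eta'\Phi$ and $\chi\ge\phi$. The function $\chi$ is smooth, non-negative, supported in $B_3$ and radial in $x$. Therefore $|\partial_t\chi|\le Ct$ and $|D_y\chi|^2\le C\chi$, so that $|\nu\cdot D\chi|\le C|\nu\cdot x|+C\chi^{1/2}|\nu_L|$. It follows that
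\[
\dv_V(\chi x)=\partial_t(t\chi)+\chi|\nu_L|^2-(\nu\cdot D\chi)(\nu\cdot x)\ge\phi-|\eta'|\Phi+\tfrac12\chi|\nu_L|^2-C(\nu\cdot x)^2 .
\]
By \eqref{fv}, it remains to bound $\int|\eta'|\Phi$. The Jacobian $J$ of $X\mapsto(t,y)$ along $V$ satisfies $1-J\le1-J^2=t^{-2}(\nu\cdot x)^2+|\nu_L|^2$. By the area formula, $\int|\eta'|\Phi J=2\theta\int_L\Phi\,dy=\theta$. The lemma follows.
\end{proof}

\begin{lemma}\label{flatmass}
Let $\theta$ be an integer, $0<s\le1$, $|\xi|=1$ and $p\in\xi^\perp\cap B_s$. Suppose that in $B_{s/4}(p)$, $V$ is a sum of $\theta$ graphs of slope at most 1 over subsets of $\xi^\perp$. Then $F(0,s)\le CH_\xi(0,3s)+C\kappa$.
\end{lemma}

\begin{proof}
Take $s=1$ and put $\delta^2=H_\xi(0,3)+\kappa$. By \eqref{cacc}, $\int_{B_2}(h^2+|\nabla h|^2)\le C\delta^2$. For $Z$ on the segment from $0$ to $p$, \eqref{tilt} gives $|\nu\cdot(X-Z)|+|\nu\cdot p|\le|h|+C|\nabla h|$ in $B_2$. So \eqref{dZ} and \eqref{ds} yield
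\[
\Theta(0,1)=\Theta(p,1)+O(\delta^2)=\Theta(p,1/4)+O(\delta^2).
\]
Projecting a point to $\xi^\perp$ does not decrease $\phi_{p,1/4}$, and the area element of each graph is at most $1+C|\nabla h|^2$. Hence $\Theta(p,1/4)\le\theta+C\delta^2$.
\end{proof}

\section{Non-concentration near the axis}

For a rescaling $V$ and $\delta>0$, we say that $(V,\delta)$ is \emph{$\gamma$-fine} if
\[
0\in T,\qquad Q\le\delta\le\gamma E,\qquad\kappa\le\gamma\delta^2 .
\]
A \emph{fine sequence} is a sequence of $\gamma_k$-fine pairs $(V_k,\delta_k)$ with $\gamma_k\to0$. Since $E\le C$, we then have $\delta\to0$ and $\kappa\to0$. The coarse excess $E$ may or may not tend to zero.

Consider a fine sequence together with axes $L$ such that
\begin{equation}\label{axis}
\int_{B_{20}}|\nu_L|^2\le\Lambda\delta^2
\end{equation}
for a fixed $\Lambda$. For $\Lambda=1$, such axes exist by the definition of $Q$. We rotate so that $L$ does not depend on $k$, and write
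\[
\|e\|^2=\int_{B_{20}}(\nu\cdot e)^2,\qquad D_s=\{(t,y)\in\R\times L:\ t>0,\ t^2+|y|^2<s^2\}.
\]

\begin{lemma}\label{fine}
Along a subsequence the following hold for large $k$. The constants depend on the sequence only through $\Lambda$.

{\rm(a)} $\|e\|\ge cE|e|$ for $e\in L^\perp$. If $Z\in T\cap B_{10}$ has component $\zeta$ in $L^\perp$, then $\|\zeta\|\le C\delta$. In particular $|\zeta|\le C\delta/E\to0$.

{\rm(b)} There are orthonormal bases $(w_j,\nu_j)$ of $L^\perp$, $1\le j\le2\theta$, depending on $k$, with the following property. In $B_8$, outside a neighbourhood of $L$ which shrinks to $L$, $V_k$ is the sum of $2\theta$ smooth sheets
\[
\{t\,w_j+y+u_j(t,y)\,\nu_j\},
\]
any two of which are disjoint or equal, and $\|u_j\|_{C^3(K)}\le C_K\delta$ for each compact $K\subset D_9$.

{\rm(c)} $\dist(y,T)\to0$ uniformly for $y\in L\cap\overline B_7$.

{\rm(d)} For each fixed $\tau\in(0,1)$, with $U_\tau=B_5\cap\{|x|<\tau\}$, and for all $e\in L^\perp$,
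\[
\int_{U_\tau}(\nu\cdot e)^2\le C\tau^{1/2}\|e\|^2,\qquad\int_{U_\tau}\Big((\nu\cdot x)^2+|x|^2|\nu_L|^2\Big)\le C\tau^{1/2}\delta^2 .
\]
\end{lemma}

\begin{proof}
(a) Let $(e,\xi)$ be an orthonormal basis of $L^\perp$. Then $|\nabla h|^2=(\nu\cdot e)^2+|\nu_L|^2$, and $|h|\le|\nu\cdot X|+\sqrt2|\nabla h|$ in $B_1$. By Lemma~\ref{harnack}, $E^2\le H_\xi(0,1)\le C\delta^2+C\|e\|^2$. Since $\delta/E\to0$, the first claim follows. The second follows from Lemma~\ref{harnack} and \eqref{axis}.

(b) The limit of $V_k$ has $\nu\cdot X=0$ and $\nu_L=0$ in $B_{20}$, and has $\Theta(0,1)=\theta$. So in $B_{20}$ it is a book with axis $L$ and $2\theta$ half-hyperplanes, counted with multiplicity. By (a) and Theorem~\ref{SS}, away from $L$ in $B_{10}$ the varifold $V_k$ is a sum of $2\theta$ graphs converging smoothly to these half-hyperplanes. We now use the following observation.

$(*)$ \emph{Let $\Omega$ be a connected open subset of a hyperplane containing $L$, with coordinates $(t,y)$. Suppose that $\spt V_k\cap B_{10}$ contains a graph $u$ over $\Omega$ which tends to zero locally smoothly. Then $u=\lambda t+O(\delta)$ in $C^3$ on compact subsets, for constants $\lambda\to0$.}

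Indeed, the bounds on $\nu_L$ and $\nu\cdot X$ show that $D_yu$ and $u-t\partial_tu$ are $O(\delta)$ locally in $L^2$. The function $u$ solves the Euclidean minimal surface equation up to an error which is $O(\kappa)$ with all derivatives. Differentiating in $y$ and applying interior estimates gives $D_yu=O(\delta)$ locally in $C^3$. The equation then gives $\partial_t^2u=O(\delta)$ locally in $C^2$. So $u$ is within $O(\delta)$ of an affine function. The two $L^2$ bounds show that the $y$-slope and the constant term of this function are $O(\delta)$, which proves $(*)$.

To obtain (b), write each sheet as a graph over its own hyperplane, the graph of $\lambda t$.

(c) If not, then along a subsequence $T$ misses a fixed ball centred on $L\cap\overline B_7$. By Theorem~\ref{SS} the limit book is a hyperplane, and in a smaller ball $V_k$ is a sum of ordered graphs over it. By $(*)$ these have the form $\lambda_it+O(\delta)$. They are ordered for both signs of $t$, so $\lambda_i=\lambda_1+O(\delta)$. Every sheet in (b) overlaps one of these graphs. Hence there are unit vectors $\xi=\xi_k\in L^\perp$ with $\nu_j=\pm\xi+O(\delta)$ for all $j$.

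For this $\xi$ we have $|h|\le C_\tau\delta$ on $\spt V_k\cap B_1\cap\{|x|\ge\tau\}$. Where $|x|<\tau$, \eqref{tilt} gives $|h|\le|\nu\cdot x|+\sqrt2\tau|\nabla h|$. By Lemma~\ref{height}(b),
\[
H_\xi(0,1)\le C_\tau\delta^2+C\tau^2\int_{B_1}|\nabla h|^2\le C_\tau\delta^2+C\tau^2\big(H_\xi(0,1)+\delta^2\big).
\]
For small $\tau$ this gives $E^2\le H_\xi(0,1)=O(\delta^2)$, a contradiction.

(d) By (c), $U_\tau$ is covered by at most $C\tau^{1-n}$ balls $B=B_{3\tau}(Z)$ with $Z\in T\cap B_{10}$ and with bounded overlap. Choose $\xi$ with $H_\xi(0,1)=E^2$. Lemma~\ref{height}(b), with $E$ in place of $\delta$, gives
\[
\int_{B_{20}}|\nabla h|^2\le CE^2,\qquad\int_B|\nabla h|^2\le CE^2\tau^{n-1/2}.
\]
By \eqref{tilt} and (a), the first bound gives $(\xi\cdot e)^2\le C\|e\|^2+CE^2|e|^2\le C\|e\|^2$. The second then gives
\begin{equation}\label{ball}
\int_B(\nu\cdot e)^2\le C\tau^{n-1/2}\|e\|^2 .
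\end{equation}
Summing over the balls proves the first inequality.

In $B$ we have $|\nu\cdot x|\le|\nu\cdot(X-Z)|+|\nu\cdot\zeta|+3\tau|\nu_L|$. By Lemma~\ref{harnack}, \eqref{ball} and (a),
\[
\int_B(\nu\cdot x)^2\le C\tau^{n+2}\delta^2+C\tau^{n-1/2}\delta^2+C\tau^2\int_B|\nu_L|^2 .
\]
Summing and using \eqref{axis} proves the second inequality.
\end{proof}

\section{Improvement of fine excess}

\begin{lemma}\label{decay}
There are $\rho,\gamma\in(0,1)$ such that $Q(V^\rho)\le\rho^\alpha\delta$ whenever $(V,\delta)$ is $\gamma$-fine.
\end{lemma}

\begin{proof}
Fix $\rho\le1/200$ and a fine sequence. It suffices to show that, along a subsequence,
\begin{equation}\label{goal}
\limsup\delta^{-2}Q(V_k^\rho)^2\le C\rho^2
\end{equation}
with $C$ independent of $\rho$ and of the sequence. One then chooses $\rho$ with $C\rho^2<\rho^{2\alpha}$ and argues by contradiction.

Apply Lemma~\ref{fine} with $\Lambda=1$. The functions $u_j/\delta$ subconverge locally in $C^2$ to the components of a harmonic map $v:D_8\to\R^{2\theta}$, with $|v|\le C_K$ on compact sets $K$. Let $e^1,e^2$ be a basis of $L^\perp$ which is orthonormal for $\|\cdot\|$; it depends on $k$. By Lemma~\ref{fine}(a),
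\begin{equation}\label{small}
\delta\,|e^l|\le C\delta/E\to0 .
\end{equation}
On a fixed compact part of the $j$th sheet, $\nu=\nu_j+O(\delta)$. So $\nu_j\cdot e^l$ is bounded, and we may assume that it converges to some $b^l_j$. Let $S\subset\R^{2\theta}$ be the span of $b^1$ and $b^2$. Write $v=v^S+v^\perp$ for the components of $v$ in $S$ and $S^\perp$.

{\bf Step 1:} \emph{$v$ is bounded, and $v^\perp$ vanishes on $\{t=0\}$.} Let $y_0\in L\cap B_5$ and $p_0=(0,y_0)$. By Lemma~\ref{fine}(c) there are points $Z\in T$ converging to $y_0$; take $Z=0$ if $y_0=0$. Since $\|\zeta\|\le C\delta$, the vectors $(\nu_j\cdot\zeta/\delta)_j$ subconverge to some $z\in S$ with $|z|\le C$. As $\zeta\to0$, the function $\nu\cdot(X-Z)/\delta$ converges on the $j$th sheet to the $j$th component of the harmonic map
\[
G(p)=v(p)-z-(p-p_0)\cdot Dv(p).
\]
By Lemma~\ref{harnack}, the integral of $|G|^2$ over $p_0+D_s$ is at most $Cs^{n+2}$ for $s\le2$. The mean value property gives $|G(t,y_0)|\le Ct$ for $t\le1$. This says that $|\partial_t((v(t,y_0)-z)/t)|\le C/t$. Integrating from $t=1$, we get
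\[
|v(t,y_0)-z|\le Ct\,(1+|\log t|).
\]
Hence $|v|\le C$ in $D_5$, $v(t,0)\to0$ as $t\to0$, and $v^\perp\to0$ uniformly as $t\to0$. The odd extension of $v^\perp$ is therefore harmonic.

{\bf Step 2:} \emph{The even extension of $D_yv^S$ is harmonic.} Let $\chi_0(t,y)$ be smooth, even in $t$, compactly supported in $\{t^2+|y|^2<25\}$, and independent of $t$ for $|t|<2\tau$. Put $\chi=\partial\chi_0/\partial y^i$. We apply \eqref{fv} to $Y=\chi(|x|,y)\,e^l$. The right side is $O(\kappa|e^l|)$, which is $o(\delta)$ by \eqref{small}.

On the part of the $j$th sheet over $\{t>\tau\}$, the induced metric is Euclidean up to $O(\delta^2)$, and $|x|=t+O(\delta^2)$ in $C^1$. There $\dv_VY=\nabla(e^l\cdot X)\cdot\nabla\chi$ and $e^l\cdot X=(e^l\cdot w_j)t+(e^l\cdot\nu_j)u_j$. So this part contributes
\[
(e^l\cdot w_j)\int_{t>\tau}\partial_t\chi\,dt\,dy+(e^l\cdot\nu_j)\int_{t>\tau}Du_j\cdot D\chi\,dt\,dy+O(\delta^2|e^l|).
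\]
The first integral vanishes because $\chi$ is a $y$-derivative. The last term is $o(\delta)$ by \eqref{small}.

The rest of $V_k$ in the support of $Y$ lies in $U_{2\tau}$. There $\dv_VY=-(\nu\cdot e^l)(\nu_L\cdot D_y\chi)$. By Lemma~\ref{fine}(d) and \eqref{axis}, it contributes at most $C\tau^{1/4}\delta\sup|D_y\chi|$ in absolute value.

Divide by $\delta$, let $k\to\infty$, and integrate by parts, using $\partial_t\chi=0$ at $t=\tau$. Then let $\tau\to0$ with $\chi$ fixed. We obtain
\begin{equation}\label{neumann}
\int_{D_5}(b^l\cdot v)\,\Delta\frac{\partial\chi_0}{\partial y^i}\,dt\,dy=0 .
\end{equation}
Now let $\chi_0$ be any even test function. Let $\vartheta$ be smooth and even, equal to 0 on $[-2,2]$ and to 1 outside $[-3,3]$. We may apply \eqref{neumann} to $\chi_0(0,y)+\vartheta(t/\tau)(\chi_0(t,y)-\chi_0(0,y))$. The integrands stay bounded as $\tau\to0$, so \eqref{neumann} holds for $\chi_0$. This proves Step 2.

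By Steps 1 and 2, $D_yv$ extends harmonically across $\{t=0\}$. Since $\partial_t^2v=-\Delta_yv$, we conclude that
\begin{equation}\label{smooth}
|D^2v|\le C\ \text{ in }D_4,\qquad v(0)=0,\qquad\partial_{y^i}v(0)\in S .
\end{equation}

{\bf Step 3:} \emph{The new axis.} Write $\partial_{y^i}v(0)=c_{i1}b^1+c_{i2}b^2$. Let $e_1,\dots,e_{n-1}$ be the coordinate vectors of $L$, and let $L'$ be the span of
\[
e_i'=e_i+\delta\,(c_{i1}e^1+c_{i2}e^2).
\]
By \eqref{small}, $e_i'\to e_i$. The axes $L'$ satisfy \eqref{axis} with some constant $\Lambda'$. On the $j$th sheet, locally away from $L$,
\[
\delta^{-1}\nu\cdot e_i'\to\partial_{y^i}v_j(0)-\partial_{y^i}v_j(p),\qquad\delta^{-1}\nu\cdot X\to v_j(p)-p\cdot Dv_j(p).
\]
By \eqref{smooth}, these limits are bounded in $D_4$ by $C|p|$ and $C|p|^2$ respectively.

Let $x'$ be the component of $X$ normal to $L'$, so that $\nu\cdot x'=\nu\cdot X-\nu_{L'}\cdot X$. Put $s=200\rho$. We use the limits above where $|x'|\ge\tau$, and Lemma~\ref{fine}(d) for $L'$ where $|x'|<\tau$. This gives
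\[
\limsup\delta^{-2}\int_{B_{3s}}\Big((\nu\cdot x')^2+|x'|^2|\nu_{L'}|^2\Big)\le Cs^{n+4}+C(\Lambda')\,\tau^{1/2}.
\]
Let $\tau\to0$. Each sheet crosses each of the circles in Lemma~\ref{bookmass} (taken about $L'$) exactly once, so that lemma applies. Together with \eqref{mono} it gives \eqref{goal}.
\end{proof}

\section{The Minimum Distance Theorem}\label{MD}

The following statement covers classical cones and books which collapse to a hyperplane. It is the only place where ($\mathcal S3$) is used.

\begin{theorem}[{\sc Minimum Distance Theorem}]\label{nofine}
There is no fine sequence.
\end{theorem}

\begin{proof}
{\bf Step 1:} \emph{Iteration.} Let $\rho,\gamma$ be as in Lemma~\ref{decay}. We claim that if $(V,\delta)$ is $\gamma'$-fine with $\gamma'$ small enough, then
\begin{equation}\label{iter}
Q(V^s)\le C\delta s^\alpha\quad\text{and}\quad E(V^s)\ge\tfrac12E(V)\qquad\text{for }0<s\le1 .
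\end{equation}
Suppose that $(V^{\rho^i},\rho^{i\alpha}\delta)$ is $\gamma$-fine for $0\le i\le m$. By Lemma~\ref{height}(a), $E(V^s)\ge E(V^{\rho^i})-C\rho^{i\alpha}\delta$ for $\rho^{i+1}\le s\le\rho^i$. Summing gives $E(V^s)\ge E(V)-C\delta\ge\frac12E(V)$ for $s\ge\rho^{m+1}$. By Lemma~\ref{decay}, and since $\kappa(V^s)=s^2\kappa(V)$, the pair with $i=m+1$ is $\gamma$-fine too. So all these pairs are $\gamma$-fine. The bound on $Q$ at intermediate scales follows from \eqref{mono}.

Suppose now that a fine sequence exists, and let $Z_0\in N$ be the centre of a late term. By \eqref{iter}, a tangent cone $\mathbf C=\lim W_{Z_0,r_i}$ has $Q=0$ and $E>0$. So it is a classical cone of density $\theta$. From now on constants may depend on $\mathbf C$.

Only the points of the axis of $\mathbf C$ have density at least $\theta$. Hence the recentrings of $W_{Z_0,r_i}$ at points of $T\cap B_1$ also converge to $\mathbf C$. Fix a small $\delta>0$, and then fix $V=W_{Z_0,r_i}$ with $i$ large. Every recentring $\tilde V$ of $V$ at a point of $T\cap B_1$ then satisfies \eqref{iter}, with $E(\tilde V)\ge c$. Thus all the pairs $(\tilde V^s,C\delta s^\alpha)$ are $\gamma''$-fine, with $\gamma''$ as small as we wish.

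{\bf Step 2:} \emph{$T$ is a $C^{1,\alpha}$ submanifold.} The constants in Lemma~\ref{fine} do not depend on the sequence. So, by contradiction, its conclusions (a)--(c) hold with any fixed accuracy for all the pairs just described.

We transfer them to the coordinates of $V$. At scale $s$, the change of coordinates is within $O(\kappa s)$ in $C^2$ of an affine map close to a translation. Such an affine map alters our estimates only by bounded factors, and $\kappa s\le\delta s^\alpha$. Hence for $Z\in T\cap B_1$ and $0<s\le1$ there is an axis $L_{Z,s}$ with the following properties.
\begin{itemize}
\item[(i)] $s^{-n}\int_{B_{50s}(Z)}|\nu_{L_{Z,s}}|^2\le C\delta^2s^{2\alpha}$, and for every unit vector $e$,
\[
\dist(e,L_{Z,s})^2\le Cs^{-n}\int_{B_{25s}(Z)}(\nu\cdot e)^2+C\delta^2s^{2\alpha}.
\]
\item[(ii)] $T\cap\overline B_s(Z)$ lies within $C\delta s^{1+\alpha}$ of $Z+L_{Z,s}$, and $(Z+L_{Z,s})\cap B_s(Z)$ lies within $s/10$ of $T$.
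\item[(iii)] Each $X\in\spt V\cap\overline B_s(Z)$ at distance at least $s/2$ from $Z+L_{Z,s}$ is regular. At such a point, with $A$ the second fundamental form,
\[
s|A|+|\nu_{L_{Z,s}}|+s^{-1}|\nu\cdot(X-Z)|\le C\delta s^\alpha .
\]
\end{itemize}
By (i), the angle between $L_{Z,s}$ and $L_{Z',s'}$ is at most $C\delta s^\alpha$ whenever $|Z-Z'|\le s$ and $s/2\le s'\le s$. So $L_{Z,s}$ is within $C\delta s^\alpha$ of a limit $L_Z$, the map $Z\mapsto L_Z$ is $\alpha$-H\"older, and all these axes are within $C\delta$ of $L=L_{0,1}$. By (ii), for $Z,Z'\in T\cap\overline B_{1/2}$,
\begin{equation}\label{taylor}
\dist(Z'-Z,L_Z)\le C\delta\,|Z'-Z|^{1+\alpha}.
\end{equation}
In particular $T\cap\overline B_{1/2}$ is the graph of a $C\delta$-Lipschitz map $g$ from a compact set $K\subset L$ to $L^\perp$, with $g(0)=0$.

Suppose that $y_0\in L\cap B_{1/8}$ is not in $K$. Let $y_1\in K$ be nearest to $y_0$, and put $s=|y_0-y_1|$ and $Z=g(y_1)+y_1$. Apply (ii) to the point of $Z+L_{Z,s}$ over $\frac12(y_0+y_1)$. This gives a point of $K$ within $s/2+s/10$ of $y_0$, which is impossible. So $g$ is defined on all of $L\cap B_{1/8}$. By \eqref{taylor} its graph has tangent space $L_Z$ at $Z$, and hence $g\in C^{1,\alpha}$.

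{\bf Step 3:} \emph{The sheets are $C^{1,\alpha}$ up to $T$.} For $X=x+y$ with $|y|<1/8$, write $x-g(y)=s\,\omega$ with $s\ge0$ and $|\omega|=1$. Put $\Pi(X)=(s,y)$, and let $M$ be the part of $\spt V$ where $|y|<1/8$ and $0<s<1/8$.

For $X\in M$, apply (iii) with $Z=g(y)+y$. It shows that $M$ is smooth, and that $T_XM$ is within $C\delta s^\alpha$ of $\R\omega+L_Z$. On the latter hyperplane $D\Pi$ is almost an isometry and $D\omega$ vanishes. So $\Pi$ is a proper local diffeomorphism from $M$ to the convex set $(0,1/8)\times(L\cap B_{1/8})$. Consequently $M$ has finitely many components, and each is parametrised by a Lipschitz inverse $\Psi$ of $\Pi$.

In this parametrisation, $|D\nu|+|D\omega|\le Cs^{\alpha-1}$. Join two points at distance $d$ by a path of length $O(d)$ which first moves in the $s$-direction into $\{s\ge cd\}$, then across, and then back. Integrating along it shows that $\nu$ and $\omega$ are $\alpha$-H\"older. Now $D\Psi$ is the inverse of $D\Pi|_{T_XM}$, which depends smoothly on $\nu$, $\omega$ and $Dg$. So $\Psi$ extends to $s=0$ as a $C^{1,\alpha}$ embedding, with boundary values $g(y)+y$.

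Thus near $0$, $\spt V$ is a finite union of embedded $C^{1,\alpha}$ hypersurfaces with common boundary $T$ which are otherwise disjoint. The point $Z_0$ is singular because $\mathbf C$ is a classical cone. This contradicts ($\mathcal S3$).
\end{proof}

\begin{corollary}\label{nocone}
No sequence of rescalings with $\kappa\to0$ converges to a classical cone of density at most $\theta$.
\end{corollary}

\begin{proof}
The singular set of a classical cone is not small in any ball about $0$. So by Theorem~\ref{SS}, along a subsequence there are points of $T$ converging to $0$, and the density of the cone equals $\theta$. Recentre at these points. Then $Q\to0$, while $E$ has a positive limit. The choice $\delta=Q+\kappa^{1/4}$ gives a fine sequence.
\end{proof}

\section{Properties of coarse blow-ups}\label{coarse}

Fix a unit vector $\xi$. Let $P=\xi^\perp$ and $P_s=P\cap B_s$, and let $\pi$ be the projection to $P$. A \emph{flat sequence} is a sequence of rescalings $V_k$ and positive numbers $\e_k\to0$ such that, for a fixed $\Lambda$,
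\[
0\in T,\qquad f+H_\xi(0,1)\le\Lambda\e^2,\qquad\kappa=o(\e^2).
\]
By Lemma~\ref{height}(b), \eqref{mono} and the constancy theorem, $V_k\to\theta|P|$ in $B_{30}$. In particular $\theta$ is an integer, which we call $q$. Along a subsequence, $T\cap\overline B_9$ converges in Hausdorff distance to a compact set $\Gamma\subset P$ containing $0$. Test functions which depend only on $\pi X$ are tacitly cut off away from $P$.

\begin{lemma}\label{blowup}
Along a further subsequence there is a continuous map $v=(v_1,\dots,v_q):P_4\to\R^q$, with $v_1\le\dots\le v_q$, $v(0)=0$ and $|v|\le C(\Lambda)$, such that the following hold.

{\rm(a)} Over compact subsets of $P_4\setminus\Gamma$, $V_k$ is a sum of ordered graphs $u_j$ with $u_j/\e\to v_j$ smoothly, and each $v_j$ is harmonic there. On $\Gamma$ all the $v_j$ agree.

{\rm(b)} For $\chi\in C_c(B_4)$ and affine $\ell:P\to\R$,
\[
\int\chi\,(h/\e-\ell\circ\pi)^2\to\sum_j\int_P\chi\,(v_j-\ell)^2\,d\Hm^n .
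\]

{\rm(c)} The mean $\bar v=q^{-1}\sum_jv_j$ is harmonic in $P_4$.
\end{lemma}

We call $v$ a \emph{coarse blow-up}.

\begin{proof}
On $P_9\setminus\Gamma$, the graphs and their harmonic limits come from Theorem~\ref{SS}, Lemma~\ref{height}(b) and interior estimates. Let $Z,Z'\in T\cap\overline B_9$ with $s=|Z-Z'|\le5$. Applying Lemma~\ref{height}(b) in the balls $B_s(Z)\subset B_{2s}(Z')$ gives $|h(Z)-h(Z')|\le C\e s^{3/4}$. So the restrictions of $h/\e$ to $T\cap\overline B_9$ subconverge to a H\"older function on $\Gamma$, bounded by $C$ and vanishing at $0$. We define every $v_j$ on $\Gamma$ to be this function.

Let $p\in P_4\setminus\Gamma$, let $z\in\Gamma$ be nearest to $p$, and put $d=|p-z|<4$. Lemma~\ref{height}(b) with $s=2d$ and the mean value property in $P\cap B_d(p)$ give $|v(p)-v(z)|\le Cd^{3/4}$. Hence $v$ is bounded and continuous, and $|v(p)-v(z')|\le C|p-z'|^{3/4}$ for every $z'\in\Gamma$.

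For (b), cover $\Gamma\cap\spt\chi$ by at most $Cs^{-n}$ balls $B_s(z)$ with $z\in\Gamma$. On each of them, for large $k$, both $h/\e$ and the $v_j$ are within $Cs^{3/4}$ of $v_1(z)$ in root mean square. Use a partition of unity, the convergence $V_k\to q|P|$ in these balls, and (a) elsewhere. Then let $s\to0$.

For (c), let $\chi\in C_c^\infty(P_4)$, extended to be independent of $h$. Apply \eqref{fv} to $Y=hD\chi-\chi\xi$. This gives $\int h\dv_VD\chi=O(\kappa)$. Here $\dv_VD\chi=\Delta\chi+O(|\nabla h|^2)$, so $\int h\,\Delta\chi=O(\e^2)$. Comparing (b) for $\ell=0$ and $\ell=1$ shows that $\e^{-1}\int h\,\Delta\chi\to q\int_P\bar v\,\Delta\chi\,d\Hm^n$. So this limit is zero.
\end{proof}

\noindent{\bf Remarks:} {\bf(1)} Let $\ell$ be linear, and let $\xi'=\xi'_k$ be the unit normal near $\xi$ to the graph of $\e\ell$. By (b), for $0<s\le1$,
\begin{equation}\label{tilted}
\e^{-2}H_{\xi'}(0,s)\to s^{-n-2}\sum_j\int_P\phi_{0,s}(v_j-\ell)^2\,d\Hm^n .
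\end{equation}

{\bf(2)} \emph{Suppose that a rescaling contains two graphs of slope at most 1 over a disc of radius $1/4$ in $P$, both lying in $B_{7/8}$, whose heights differ everywhere by at least $d$. Then $E\ge cd$.} Indeed, let $\xi'$ be a unit vector. If $|\xi'\cdot\xi|\ge1/2$, the values of $\xi'\cdot X$ at corresponding points of the graphs differ by at least $d/2$. Otherwise $\xi'\cdot X$ increases at a definite rate in a fixed direction along each graph.

\begin{lemma}\label{nokink}
Let $e\in P$ be a unit vector and $t=e\cdot X$. Suppose that a coarse blow-up has $\bar v=0$, and that $v=at$ for $t\ge0$ and $v=bt$ for $t\le0$, where $a,b\in\R^q$. Then $a=b=0$.
\end{lemma}

\begin{proof}
Suppose not. By symmetry we may assume $a\ne0$. Let $L=P\cap e^\perp$. The function $v_q-v_1\ge0$ vanishes on $L$ and is positive for $t>0$. By the maximum principle, $L\cap B_4\subset\Gamma$. Covering by $C\tau^{1-n}$ balls centred in $T$ and using Lemma~\ref{height}(b), we get, for large $k$,
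\[
\int_{B_{7/2}\cap\{|t|<\tau\}}|\nabla h|^2\le C\tau^{1/2}\e^2 .
\]
The open side $\{t>0\}$ of $P_4$ misses $\Gamma$, so the convergence is smooth there. The same holds for $\{t<0\}$ if $b\ne0$. If $b=0$, then Lemma~\ref{blowup}(b) and \eqref{cacc} give $\int|\nabla h|^2=o(\e^2)$ locally on that side. In either case,
\begin{equation}\label{energy}
\int_{B_{7/2}}|\nu_L|^2=o(\e^2),\qquad\int\phi_0\,(\nu\cdot e)^2=\tfrac12\big(|a|^2+|b|^2\big)\e^2+o(\e^2),
\end{equation}
where $\phi_0=\phi\circ\pi$.

We now compute $F(0,1)$. Put $\phi_1(X)=\phi_0(X-2e)$ and $\chi(X)=\int_0^2\phi_0(X-\sigma e)\,d\sigma$. Then
\[
\dv_V(\chi e)=(\phi_0-\phi_1)\big(1-(\nu\cdot e)^2\big)-(\nu\cdot e)(\nu_L\cdot D\chi).
\]
The last term has integral $o(\e^2)$. The function $\phi_1$ is supported where $t\ge1$. There, on the $j$th graph, $1-(\nu\cdot e)^2$ times the area element equals $1-\frac12a_j^2\e^2+o(\e^2)$. So \eqref{fv} gives
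\begin{equation}\label{flux}
\int\phi_0\big(1-(\nu\cdot e)^2\big)=q-\tfrac12|a|^2\e^2+o(\e^2).
\end{equation}
Next, $\phi=\phi_0-\frac12\psi h^2+O(h^4)$ and $\int_P\psi t^2\,d\Hm^n=1$. By Lemma~\ref{blowup}(b),
\[
\int(\phi-\phi_0)=-\tfrac14\big(|a|^2+|b|^2\big)\e^2+o(\e^2).
\]
Adding this to \eqref{flux} and the second formula of \eqref{energy}, we find
\[
F(0,1)=\tfrac14\big(|b|^2-|a|^2\big)\e^2+o(\e^2).
\]
Since $0\in T$, \eqref{mono} forces $|b|\ge|a|>0$. We may therefore exchange the two sides, and conclude that $|a|=|b|$ and $F(0,1)=o(\e^2)$.

With \eqref{energy}, this shows that the rescalings $V_k^{1/100}$ have $Q^2+\kappa=o(\e^2)$. By Remark (2) they have $E\ge c\e$, for some $c>0$ independent of $k$. Choose $\delta=o(\e)$ with $Q^2+\kappa=o(\delta^2)$. We obtain a fine sequence, contrary to Theorem~\ref{nofine}.
\end{proof}

\begin{theorem}\label{collapse}
Every coarse blow-up satisfies $v_1=\dots=v_q$ in $P_1$.
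\end{theorem}

\begin{proof}
Suppose that $w=v_q-v_1$ is positive at some $p\in P_1$. In this proof constants may depend on $v$ and $p$. Let $z\in\Gamma$ be nearest to $p$, and put $d=|p-z|<1$, $e=(p-z)/d$ and $t=e\cdot X$. In the disc $P\cap B_d(p)$ the function $w$ is positive and harmonic. By Harnack's inequality,
\begin{equation}\label{hopf}
w\ge c\,\dist(\cdot\,,\partial B_d(p))\qquad\text{in this disc.}
\end{equation}

{\bf Step 1:} \emph{A homogeneous blow-up.} Take $Z_k\in T$ with $Z_k\to z$, and put $s_i=2^{-i}$. By Lemma~\ref{harnack} we may assume that $m_i=\lim_k\e_k^{-2}F(Z_k,100s_i)$ exists for every $i\ge2$. By \eqref{mono}, the $m_i$ are non-negative and non-increasing. So $m_i-m_{i+1}\to0$.

Let $V_i'$ be obtained by recentring $V_k$ at $Z_k$ and dilating by $1/s_i$, where $k=k(i)$. If $k(i)$ increases fast enough, the $V_i'$ satisfy
\[
H_\xi(0,1)\to0,\qquad f\le C\e_k^2,\qquad E\ge c\e_k,\qquad\int_{B_{50}}(\nu\cdot X)^2=o(\e_k^2).
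\]
The second of these is Lemma~\ref{harnack}. The third follows from \eqref{hopf} and Remark (2). The fourth follows from \eqref{drop} and $m_i-m_{i+1}\to0$. Since $\Gamma$ misses $B_d(p)$, we may also arrange that $t\le o(1)$ on the set $T\cap\overline B_9$ of $V_i'$.

Put $\e_i'=E(V_i')$. After rotations tending to the identity, the minimum defining $E(V_i')$ is attained at $\xi$. Then $(V_i',\e_i')$ is a flat sequence. Let $v'$ be a coarse blow-up of it. The corresponding set $\Gamma'$ lies in $\{t\le0\}$, and $\int_P\phi|v'|^2\,d\Hm^n=1$. Off $\Gamma'$, the last estimate above gives $X\cdot Dv'=v'$.

The harmonic function $\bar v'$ satisfies this equation for $t>0$. So it satisfies it everywhere, and is linear. By the minimality of $\xi$ and \eqref{tilted} with $\ell=\bar v'$,
\[
1\le\sum_j\int_P\phi\,(v_j'-\bar v')^2\,d\Hm^n=1-q\int_P\phi\,(\bar v')^2\,d\Hm^n .
\]
Hence $\bar v'=0$, and so $v'=0$ on $\Gamma'$. Along each ray, $v'(X)/|X|$ is continuous, and is locally constant where it is non-zero. It is therefore constant. Thus $v'$ is homogeneous of degree 1, and we extend it to all of $P$.

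{\bf Step 2:} \emph{$v'$ is linear on each side of $\{t=0\}$.} A continuous, non-negative, superharmonic function on a half-space, homogeneous of degree 1, is a multiple of $|t|$. To see this, subtract the largest multiple of $|t|$ lying below it. If the remainder were not zero, it would be at least a positive multiple of a Green's function of the half-space near $0$. It would then be at least $c|t|$ near $0$, and hence everywhere, which contradicts maximality.

In $\{t>0\}$ this applies to the harmonic functions $v_{j+1}'-v_j'$. Since $\bar v'=0$, we get $v'=at$ there.

The function $w'=v_q'-v_1'\ge0$ is continuous, and is harmonic where it is positive. So it is subharmonic. It vanishes on $\{t=0\}$. Comparing it with the harmonic function having the same boundary values on a half-ball, and using homogeneity, gives $w'\le C|t|$ in $\{t<0\}$. The fact above, applied to $C|t|-w'$, shows that $w'$ is a multiple of $|t|$ there. If the multiple is zero, then $v'=0$ on this side. Otherwise $\Gamma'$ misses this side of $P_4$, and $v'=bt$ as before.

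Since $v'\not\equiv0$, this contradicts Lemma~\ref{nokink}.
\end{proof}

\section{The Sheeting Theorem}\label{sheeting}

We need decay of the coarse excess only at a point where $T$ is touched by a ball. The ball supplies the graphical region required by Lemma~\ref{flatmass}.

\begin{lemma}\label{flatdecay}
There are $\rho,\gamma\in(0,1)$ and $C_0$ with the following property. Let $V$ be a rescaling with $0\in T$, and let $\xi,p$ be unit vectors such that
\[
T\cap B_{1/2}(p/2)=\emptyset,\quad|\xi\cdot p|\le\tfrac1{10},\quad f+H_\xi(0,1)\le\e^2\le\gamma,\quad\kappa\le\gamma\e^2 .
\]
Then there is a unit vector $\xi'$ with $|\xi'-\xi|\le C_0\e$ and $f(V^\rho)+H_{\xi'}(0,\rho)\le\rho\,\e^2$.
\end{lemma}

\begin{proof}
Fix $\rho\le1/600$, and consider a sequence satisfying the hypotheses with $\gamma\to0$. We may assume that $\xi$ is fixed and that $p$ converges. This is a flat sequence with $\Lambda=1$. By Theorem~\ref{collapse}, all components of its coarse blow-up equal $\bar v$ in $P_1$. This function is harmonic, is bounded by $C$, and vanishes at $0$.

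Take $\ell=D\bar v(0)$ in \eqref{tilted}. Then $|\xi'-\xi|\le C\e$, and $H_{\xi'}(0,s)\le(Cs^2+o(1))\e^2$ for each $s\le1/2$.

Put $s=100\rho$, and let $p'$ be the projection of $sp/2$ to $(\xi')^\perp$. For large $k$ we have $B_{s/3}(p')\subset B_{s/2}(sp/2)\subset B_{1/2}(p/2)$, so this ball misses $T$. By Theorem~\ref{SS}, Lemma~\ref{flatmass} applies with $\xi'$ and $p'$. With \eqref{mono} it gives $f(V^\rho)\le(C\rho^2+o(1))\e^2$. The constants are independent of $\rho$ and of the sequence. So for small $\rho$ the lemma follows by contradiction.
\end{proof}

\begin{theorem}[{\sc Sheeting Theorem}]\label{sheet}
If some tangent cone of $W$ at $Z_0$ is a hyperplane of multiplicity $q=\theta$, then $Z_0\in\reg W$.
\end{theorem}

\begin{proof}
Let $d(X)=\dist(X,T)$ for $X\in\spt W$, with distances and balls taken in $N$. If $d=0$ near $Z_0$, then $Z_0$ is regular by fact (A) of Section~\ref{statement}. We assume that $d$ is positive at points arbitrarily near $Z_0$, and derive a contradiction.

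{\bf Step 1:} \emph{A touching ball at a flat scale.} We find points $X_k\to Z_0$ in $\spt W\setminus T$ with the following property. If $r_k=d(X_k)$ and $Z_k\in T$ is nearest to $X_k$, then $W_{Z_k,r_k}$ subconverges to a hyperplane of multiplicity $q$.

Let $W_{Z_0,s_k}$ converge to the given tangent cone. Put $K_k=\spt W\cap\overline B_{s_k}(Z_0)$ and $\mu_k=s_k^{-1}\max_{K_k}d\in(0,1]$. If $\mu_k\not\to0$, take $X_k$ to maximise $d$ on $K_k$.

If $\mu_k\to0$, we use Ekeland's device. Choose $Y_k\in\spt W\setminus T$ within $s_k/2$ of $Z_0$, and let $X_k$ maximise $d(X)-\sqrt{\mu_k}\dist(X,Y_k)$ on $K_k$. Then $0<r_k\le\mu_ks_k$, $\dist(X_k,Y_k)\le\sqrt{\mu_k}\,s_k$, and
\begin{equation}\label{ekeland}
d(X)\le r_k+\sqrt{\mu_k}\,\dist(X,X_k)\qquad\text{for }X\in K_k .
\end{equation}
We have $Z_k\to Z_0$ and $\Theta(Z_k)\ge q=\Theta(Z_0)$. By monotonicity, a limit of $W_{Z_k,r_k}$ is a cone of density $q$. Its points of density at least $q$ form a linear subspace. By \eqref{ekeland}, the whole support of the cone lies within distance 1 of this subspace. So the support equals the subspace, and the cone is a hyperplane of multiplicity $q$.

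{\bf Step 2:} \emph{Decay at the touching point.} Fix a large $k$ and let $V=W_{Z_k,r_k}$. The point $X_k$ corresponds to a unit vector $p$ close to the limit hyperplane. The geodesic ball of radius 1 about $p$ misses $T$. Its boundary is $C^2$-close to a Euclidean unit sphere and has normal $p$ at $0$, so it contains $B_{1/2}(p/2)$.

Thus Lemma~\ref{flatdecay} applies to $V$, with $\e$ and $|\xi\cdot p|$ as small as we wish. The condition on $T$ is inherited by $V^s$ for $s<1$. So we may apply the lemma successively to $V^{\rho^i}$, with $\rho^{i/2}\e$ in place of $\e$. The normal moves by at most $C_0\rho^{i/2}\e$ at step $i$, so the condition $|\xi\cdot p|\le1/10$ persists. The normals converge to a unit vector, again called $\xi$, for which
\begin{equation}\label{rate}
f(V^s)+H_\xi(0,s)\le Cs\qquad\text{for }0<s\le1 .
\end{equation}
In particular $V^s\to q|P|$ as $s\to0$, where $P=\xi^\perp$.

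{\bf Step 3:} \emph{The sheets cannot approach each other this fast.} Let $e$ be the unit vector along the projection of $p$ to $P$, and let $U=P\cap B_1(e)$. The set $T$ of $V^s$ misses $B_{1/(2s)}(p/(2s))$. As $s\to0$ these balls exhaust the half-space $\{X\cdot p>0\}$, which contains $U$. By Theorem~\ref{SS}, over each compact subset of $U$ and for small $s$, $V^s$ is a sum of $q$ ordered graphs.

Let $w_s$ be the top graph minus the bottom one. Then $w_s>0$, since a point common to all $q$ graphs would lie in $T$. The function $w_s$ solves a homogeneous linear elliptic equation whose coefficients converge smoothly to those of the Laplacian. By the Harnack inequality and \eqref{rate},
\begin{equation}\label{upperw}
w_s(e)\le Cs^{1/2}.
\end{equation}
Every subsequential limit of $w_s/w_s(e)$ is a positive harmonic function on $U$ with value 1 at the centre $e$. By Harnack's inequality for a ball, its value at $\lambda e$ is at least $2^{1-n}\lambda$ for $0<\lambda<1$. Hence, for fixed $\lambda$ and all small $s$,
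\[
w_{\lambda s}(e)=\lambda^{-1}w_s(\lambda e)\ge2^{-n}w_s(e).
\]
If $\lambda^{1/2}<2^{-n}$, iterating this inequality contradicts \eqref{upperw}.
\end{proof}

\section{The Regularity and Compactness Theorem}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W\in\mathcal S_\alpha$. The hypothesis $(H_1)$ holds because $\Theta\ge1$ on $\spt W$. We assume $(H_\theta)$ and prove $(H_{\theta+1/2})$.

Let $Z\in\sing W$ with $\Theta(Z)<\theta+\frac12$. Suppose that a tangent cone at $Z$ has the form $\mathbf C=\mathbf C'\times\R^{n-2}$. By fact (C), the link of $\mathbf C'$ is a geodesic network in $\mathbf S^2$.

Suppose that three or more arcs meet at a point of the link. The tangent cone to $\mathbf C$ at that point is a classical cone. Its density is a half-integer not exceeding $\Theta(Z)$, and so is at most $\theta$. By a diagonal argument it is a limit of rescalings of $W$. This contradicts Corollary~\ref{nocone}.

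So the link is a union of disjoint great circles, and hence a single one. Thus $\mathbf C$ is a hyperplane of integer multiplicity $q\le\theta$. If $q<\theta$, a neighbourhood of $Z$ misses $T$, and Theorem~\ref{SS} shows that $Z$ is regular. If $q=\theta$, Theorem~\ref{sheet} shows the same. Both contradict the choice of $Z$.

Hence no tangent cone at $Z$ has this form, and fact (B) gives $(H_{\theta+1/2})$. By induction $(H_\theta)$ holds for every $\theta$, so $\Hm^{n-2}(\sing W)=0$. Theorem~\ref{SS}, applied in charts to the constant sequence, proves (a).

For (b), Allard's compactness theorem gives a subsequence converging to a stationary integral varifold $W$. By (a), Theorem~\ref{SS} applies to this subsequence. So $\sing W$ is small, which implies ($\mathcal S3$), and the convergence is smooth away from $\sing W$. A normal variation compactly supported in a two-sided part of $\reg W$ lifts to the approximating graphs, so ($\mathcal S2$) passes to the limit. Thus $W\in\mathcal S_\alpha$.
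\end{proof}

\noindent{\bf Remark:} The theorem also holds for $n=1$. Part (a) follows from fact (C), since a junction of a geodesic network is a classical singularity. Part (b) then follows from the case $n=2$ by taking the product with a circle.

\end{document}
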